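\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Chat}{\hat{\mathbb C}}
\newcommand{\mc}{\mathcal}
\newcommand{\dd}{\mathrm d}
\newcommand{\vare}{\varepsilon}
\newcommand{\pslt}{\mathsf{PSL}_2(\mathbb C)}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\vol}{vol}
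\newcommand{\WP}{\mathrm{WP}}
\newcommand{\Leb}{\mathrm{Leb}}

\title[A holographic principle for SLE]{Renormalized volume and a holographic principle for SLE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that SLE loops arise as limit sets of random hyperbolic $3$-manifolds weighted by their renormalized volume $V_R$. Fix one boundary component of a quasi-Fuchsian manifold, and sample the other from a Teichm\"uller ball with density $\exp(-\frac{26-c}{6\pi}V_R)$ against Weil--Petersson volume, where $c\le 0$. Let the systole of the fixed surface tend to infinity, and let the radius of the ball tend to infinity along a suitable sequence. We prove that the limit set, seen from a random point of the sampled boundary component, converges in the Carath\'eodory sense to the SLE loop of central charge $c$. The same holds for the density $\exp(\frac{c}{6\pi}V_R)$ against the Lebesgue measure of the Bers embedding. In particular, uniform sampling produces Werner's self-avoiding loop.
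\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Jordan curve in $\Chat=\partial\mathbb H^3$ bounds two Epstein--Poincar\'e surfaces in hyperbolic $3$-space. Bridgeman, Bromberg, Vargas Pallete and Wang \cite{BBVW} proved that, for a sufficiently smooth curve, four times the renormalized volume between these surfaces equals the universal Liouville action of \cite{TT06}. This action is $\pi$ times the Loewner energy \cite{Wang}, which is the action functional of the Schramm--Loewner evolution (SLE) loop measure \cite{CW}. Their identity is thus a holographic description of the classical limit of SLE. They point out that they know of no holographic principle for SLE itself, even as a conjecture. One obstacle is that almost every SLE loop has infinite action.

In this work we formulate and prove such a principle. The bulk objects are quasi-Fuchsian manifolds. Their limit sets are fractal, but they have finite renormalized volume and vary in finite-dimensional families. They can therefore be sampled with the Boltzmann weight of three-dimensional gravity, and we show that SLE appears in the thermodynamic limit.

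Let $Y$ be a closed hyperbolic surface, with area $|Y|$ and systole $\sys Y$. Its Bers slice $B_Y$ is a bounded domain in the space of holomorphic quadratic differentials on $Y$ and is a model of Teichm\"uller space. A point $\psi\in B_Y$ determines a quasi-Fuchsian manifold with conformal boundary $Y\sqcup X$, limit set $\Lambda$ and renormalized volume $V_R(\psi)$. We write $B_Y(R)$ for the closed Teichm\"uller ball of radius $R$ about the Fuchsian point $0$.

We describe the shape of a loop by its exterior Riemann map. Let $\Sigma$ be the compact space of univalent functions
\[
g(\zeta)=\zeta+b_1\zeta^{-1}+b_2\zeta^{-2}+\cdots
\]
on $\D^*=\Chat\smallsetminus\overline\D$, with the Carath\'eodory topology of locally uniform convergence.

\begin{df}\label{df:view}
Let $\Omega^*$ be the component of $\Chat\smallsetminus\Lambda$ that covers $X$. Given a unit tangent vector $u$ of $X$, choose a conformal map $G:\D^*\to\Omega^*$ such that the derivative of $G(1/\zeta)$ at $0$ points along a lift of $u$. There is a unique M\"obius map $A$ with $g_u:=A\circ G\in\Sigma$, and $g_u$ does not depend on the lift. We let $\nu_\psi$ be the law of $g_u$ when $u$ is uniformly distributed.
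\end{df}

Thus $\nu_\psi$ is the law of the limit set seen from a random point of $X$. On the other side of the correspondence is Zhan's SLE$_\kappa$ loop measure \cite{Zhan}, for $0<\kappa\le4$, with central charge
\[
c=13-\frac{3\kappa}{2}-\frac{24}{\kappa}.
\]
Factoring out translations and dilations turns it into a probability measure $\nu_\kappa$ on $\Sigma$ (see Section~\ref{sec:hulls}). The range $\kappa\le 8/3$ corresponds to $c\le0$.

\begin{thm}[See Theorem~\ref{thm:main}]\label{thm:intro_wp}
Let $0<\kappa\le8/3$, and let $Y_n$ be closed hyperbolic surfaces with $\sys Y_n\to\infty$. There are radii $R_n\to\infty$ such that, if $\psi_n\in B_{Y_n}(R_n)$ has law proportional to
\begin{equation}\label{eq:wp_ensemble}
\exp\Big(-\frac{26-c}{6\pi}\,V_R\Big)\,\dd\!\vol_{\WP},
\end{equation}
then $\nu_{\psi_n}\to\nu_\kappa$ in probability. More precisely, for each weak neighborhood $\mc U$ of $\nu_\kappa$ there is $\tau>0$ such that $\PP(\nu_{\psi_n}\notin\mc U)\le e^{-\tau|Y_n|}$ for all large $n$.
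\end{thm}

In particular, a single typical manifold already exhibits the whole law of SLE. The weight in \eqref{eq:wp_ensemble} is $e^{-V_R/4\pi G_N}$, the exponential of minus the on-shell Einstein--Hilbert action, for the Newton constant determined by
\[
\frac{3}{2G_N}=26-c=13+\frac{3\kappa}{2}+\frac{24}{\kappa}.
\]
The left-hand side is the Brown--Henneaux central charge \cite{BH}.

Some cutoff is necessary, because \eqref{eq:wp_ensemble} has infinite mass on $B_Y$. Indeed, the images of a ball under the powers of a Dehn twist stay within bounded Weil--Petersson distance, so $V_R$ is bounded on them by \cite{Sch}. The choice of radius is not delicate: for a given $\mc U$, Theorem~\ref{thm:main} shows that all but a bounded number of integer radii work, as long as the systole is large compared with the radius.

The theorem has a second form, in terms of the Lebesgue measure $\dd\psi$ on quadratic differentials.

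\begin{thm}[See Theorem~\ref{thm:main}]\label{thm:intro_leb}
Theorem~\ref{thm:intro_wp} also holds with \eqref{eq:wp_ensemble} replaced by
\begin{equation}\label{eq:leb_ensemble}
\dd m:=\exp\Big(\frac{c}{6\pi}\,V_R\Big)\,\dd\psi .
\end{equation}
In particular, for a uniformly distributed point of $B_{Y_n}(R_n)$ the limit is $\nu_{8/3}$, the shape of Werner's self-avoiding loop \cite{Werner}.
\end{thm}

The Epstein--Poincar\'e surface is determined by the $2$-jet of the Riemann map \cite[Sec.\,3]{BBVW}. So the surface facing $X$, seen from a random point, converges locally to that of the SLE loop. For instance, we can compute its average mean curvature.

\begin{cor}[See Corollary~\ref{cor:H}]
In both ensembles, the total mean curvature of the Epstein--Poincar\'e surface facing $X$ satisfies
\[
\frac1{|Y_n|}\int H\,\dd a\longrightarrow\frac{9}{2(26-c)}\qquad\text{in probability.}
\]
\end{cor}

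The proof runs as follows. Conformal restriction gives integration by parts formulas for SLE along polynomial vector fields $v$. These are the \emph{Ward identities}, and they determine $\nu_\kappa$ (Theorem~\ref{thm:unique}). To obtain them in the bulk, we cut off $v$ near infinity and sum the resulting Beltrami differential over the quasi-Fuchsian group. This defines a holomorphic vector field on the space of developing maps. The variation of $V_R$ along this field is exactly the anomaly term in the Ward identity. Its divergence with respect to $\dd\psi$ is, for large systole, close to the trace of a strictly triangular operator, and so tends to zero. Integrating by parts, we find that the set of manifolds that do not look like SLE satisfies an isoperimetric inequality with constant proportional to $|Y|$. This gives the following statement, valid for all simple SLE loops.

\begin{thm}[See Theorem~\ref{thm:expansion}]\label{thm:intro_expansion}
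Let $0<\kappa\le4$ and let $\mc U$ be a neighborhood of $\nu_\kappa$. There is $\tau>0$ such that for every $R$, if $\sys Y$ is large enough, then
\[
m\{\psi\in B_Y(R):\nu_\psi\notin\mc U\}\le e^{-\tau|Y|}\,m\big(B_Y(R+1)\big).
\]
\end{thm}

The point is that $\tau$ does not depend on $R$. When $c\le0$, the Nehari bound and the positivity of $V_R$ prevent $m(B_Y(R))$ from growing at this rate for more than boundedly many steps, and Theorem~\ref{thm:intro_leb} follows. A formula of McIntyre and Teo \cite{MT} then converts Lebesgue measure into Weil--Petersson volume and accounts for the shift by $26$.

We leave three questions open. The first is the growth bound for $0<c\le1$, which is all that is needed to extend Theorems~\ref{thm:intro_wp} and \ref{thm:intro_leb} to $8/3<\kappa\le4$. The second is whether Theorem~\ref{thm:intro_leb} holds on the whole Bers slice, without a cutoff. The third is whether convergence holds in the Hausdorff topology; our results describe the limit set from the side of $X$ only.

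\bigskip

We end with some comments on earlier work. The identity of \cite{BBVW} was extended to all Weil--Petersson quasicircles by Martino \cite{Martino}. For closed surfaces, the relation between renormalized volume and Liouville action is developed in \cite{TT03,KS}. These results are deterministic.

The idea of weighting an infinite-dimensional ``Weil--Petersson volume'' by the exponential of a K\"ahler potential goes back to Airault and Malliavin \cite{AM}. Gordina, Qian and Wang \cite{GQW} discuss this formal measure in connection with SLE. The value $26-c$ of the coefficient comes from the work of Baverez and Jego on conformal welding \cite{BJ2}; see also the introduction of \cite{Bav}. In that setting the reference measure does not exist. Theorem~\ref{thm:intro_wp} realizes the formal expression as a limit of finite-dimensional Weil--Petersson integrals. For the relation between three-dimensional gravity and the quantization of Teichm\"uller space in physics, see \cite{CEZ}.

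The Ward identities of SLE are proved in \cite{GQW,BJ1}. Their use to determine the moments of the coefficients of a Riemann map is due to Chavez and Pickrell \cite{CP} for $c=0$, and to Baverez and Jego \cite{BJ1} in their proof of the uniqueness of the SLE loop measure. We need a variant without a marked interior point, and we include a short proof based on Kirillov's operators \cite{Kir}. Viewing a large space from a random point follows Benjamini and Schramm \cite{BS}.

\bigskip

Section~\ref{sec:prelim} fixes notation and collects facts on Bers slices and quasidisks. Section~\ref{sec:ward} characterizes $\nu_\kappa$ by Ward identities. Section~\ref{sec:bulk}, the core of the paper, proves their approximate version on the Bers slice. Section~\ref{sec:wp} compares Lebesgue measure with Weil--Petersson volume, and Section~\ref{sec:conc} proves the main theorems. Section~\ref{sec:finite} contains a technical finiteness statement for the SLE loop measure.

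\section{Preliminaries on loops and quasi-Fuchsian manifolds}\label{sec:prelim}

We write $\mc S(f)$ for the Schwarzian derivative and $\dd^2z$ for Euclidean area. The hyperbolic metric of a domain is $\rho\,|\dd z|^2$, so that $\rho_\D=4/(1-|\zeta|^2)^2$. The Euclidean disk of center $z$ and radius $t$ is $D(z,t)$.

\subsection{Hulls and the SLE loop measure}\label{sec:hulls}

A \emph{hull} is a compact connected set $E\subset\C$ with connected complement and more than one point. We identify a Jordan curve in $\C$ with the hull it bounds. The conformal map $g_E:\D^*\to\Chat\smallsetminus E$ fixing $\infty$ with $g_E'(\infty)>0$ can be written uniquely as
\[
g_E=a+r\,g,\qquad (r,a,g)\in\mc H:=\R_+\times\C\times\Sigma ,
\]
and we identify the space of hulls with $\mc H$. Recall that $2r\le\diam E\le4r$ and $E\subset\overline{D(a,2r)}$. For a measure $\nu$ on $\Sigma$ we put
\[
\hat\nu:=r^{-3}\,\dd r\,\dd^2a\,\nu(\dd g).
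\]
Since $r^{-3}\dd r\,\dd^2a$ is the left Haar measure of the group of maps $z\mapsto rz+a$, every Radon measure on $\mc H$ invariant under this group has the form $\hat\nu$ with $\nu$ finite.

For $0<\kappa\le4$, the SLE$_\kappa$ loop measure $\mu_\kappa$ of \cite{Zhan} is a M\"obius invariant measure on Jordan curves in $\C$. We check in Proposition~\ref{prop:finite} that it is finite on compact subsets of $\mc H$. After multiplying by a constant we may therefore write
\[
\mu_\kappa=\hat\nu_\kappa
\]
for a probability measure $\nu_\kappa$ on $\Sigma$. Weak convergence $\nu_n\to\nu_\kappa$ is equivalent to vague convergence $\hat\nu_n\to\mu_\kappa$.

\subsection{Bers slices and renormalized volume}

We refer to \cite{Ahlfors,IT} for background. Write $Y=\D/\Gamma$. Let $Q(Y)$ be the space of $\Gamma$-invariant holomorphic quadratic differentials on $\D$, with norm $\|\psi\|_\infty=\sup|\psi|/\rho_\D$. Its real dimension is $3|Y|/2\pi$.

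A \emph{developing map} is a univalent map $f:\D\to\Chat$ which extends to a quasiconformal map of $\Chat$ conjugating $\Gamma$ to a group $\Gamma_f\subset\pslt$. We put
\[
\Omega=f(\D),\qquad\Lambda=\partial\Omega,\qquad\Omega^*=\Chat\smallsetminus\overline\Omega,\qquad X=\Omega^*/\Gamma_f .
\]
The Bers slice $B_Y\subset Q(Y)$ is the set of Schwarzian derivatives of developing maps. The map $\psi\mapsto X$ identifies it with Teichm\"uller space, and $d_T=\frac12\log K$ denotes the Teichm\"uller distance. The theorems of Ahlfors--Weill and Nehari give
\begin{equation}\label{eq:nehari}
\{\|\psi\|_\infty\le\tfrac12\tanh R\}\subset B_Y(R)\subset\{\|\psi\|_\infty\le\tfrac32\}.
\end{equation}

If $\psi\in B_Y(R)$, then $\Lambda$ is an $e^{2R}$-quasicircle. A $K$-quasiconformal conjugacy is $1/K$-H\"older at fixed points, so it changes translation lengths by a factor of at most $K$. Hence $\sys X$ and all translation lengths in $\Gamma_f$ are at least $e^{-2R}\sys Y$.

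Tangent vectors to $B_Y$ are represented by $\Gamma_f$-invariant Beltrami differentials $\mu$ on $\Omega^*$. The differential of a real function $w$ has the form $\dd w(\mu)=\Re\int_Xq\mu$ for a holomorphic quadratic differential $q$ on $X$, and its norm for the Teichm\"uller metric is $\|\dd w\|=\int_X|q|$.

The renormalized volume $V_R(\psi)$ of $\mathbb H^3/\Gamma_f$ is the signed volume between its two Epstein--Poincar\'e surfaces minus half their total mean curvature. We only use the following properties. The normalization agrees with that of \cite[Sec.\,5]{BBVW}.

\begin{thm}[See \cite{TT03,KS,BBB}]\label{thm:VR}
The function $V_R$ is smooth and nonnegative on $B_Y$ and vanishes at $0$. If $G:\D^*\to\Omega^*$ is conformal, then
\[
\dd V_R(\mu)=-\Re\int_X\mu\,\mc S(G^{-1})\,\dd^2z .
\]
In particular $V_R(\psi)\le\frac32|Y|\,d_T(0,\psi)$, by the Nehari bound.
\end{thm}

\subsection{Two uniform estimates}

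Quasidisks are John domains, quasicircles are porous, and their Riemann maps are H\"older continuous. We use these standard facts in the following form.

\begin{lemma}[See \cite{GH,Pom}]\label{lem:quasi}
Let $\Lambda\subset\C$ be a $K$-quasicircle with $1/N\le\diam\Lambda\le N$. Let $\Omega$ and $\Omega^*\ni\infty$ be its complementary components, and let $\delta(z)$ be the Euclidean distance from $z$ to $\Lambda$. There are $C,\alpha>0$, depending only on $K$ and $N$, and a point $z_0\in\Omega$ with $\delta(z_0)\ge1/C$, such that the following hold.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item Each $z\in\Omega$ is joined to $z_0$ by a path $z(s)$ of length at most $C$, parametrized by arclength from $z$, with $\delta(z(s))\ge(s+\delta(z))/C$.
\item For $\vare\le1$, the set $\{\delta<\vare\}$ has area at most $C\vare^\alpha$.
\item If $z$ is at hyperbolic distance $t\ge1$ from $z_0$ in $\Omega$, or from $\infty$ in $\Omega^*$, then $\delta(z)\le Ce^{-\alpha t}$.
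\end{enumerate}
\end{lemma}

We also need that $\nu_\psi$ depends continuously on $\psi$, uniformly in the genus.

\begin{lemma}\label{lem:cont}
For every $\Phi\in C(\Sigma)$ and $\vare>0$ there is $s>0$ such that $|\nu_{\psi_1}(\Phi)-\nu_{\psi_2}(\Phi)|\le\vare$ for all $Y$ and all $\psi_1,\psi_2\in B_Y$ with $d_T(\psi_1,\psi_2)\le s$.
\end{lemma}

\begin{proof}
Rotating $u$ conjugates $g_u$ by a rotation. After averaging $\Phi$ over these conjugations, we may assume that $\Phi(g_u)$ depends only on the base point of $u$. It then defines functions $\Phi_i$ on the surfaces $X_i$, $i=1,2$, with averages $\nu_{\psi_i}(\Phi)$.

The Douady--Earle extension \cite{DE} gives an $L$-bi-Lipschitz diffeomorphism $h:X_1\to X_2$ compatible with the markings. By its conformal naturality and continuity, $L$ depends only on $s$ and tends to $1$ as $s\to0$. The lift of $h$ and the conformal map $f_2\circ f_1^{-1}$ between the other two domains fit together to an $L^2$-quasiconformal map of $\Chat$.

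Fix $x\in X_1$, and normalize as in Definition~\ref{df:view} at $x$ and at $h(x)$. We obtain $g_1,g_2\in\Sigma$ and $L^2$-quasiconformal self-maps $\omega$ of $\Chat$ and $\sigma$ of $\D^*$, both fixing $\infty$, with $\omega\circ g_1=g_2\circ\sigma$. The map $\omega$ sends the hull of $g_1$ onto the hull of $g_2$. Both hulls lie in $\overline{D(0,2)}$ and have diameter at least $2$, so all four maps range over compact families. In any limit with $L\to1$, the map $\omega$ is affine and $\sigma$ is a rotation, so $g_1$ and $g_2$ are conjugate by a rotation. Hence $\Phi_2\circ h-\Phi_1\to0$ as $s\to0$, uniformly in all the data. The Jacobian of $h$ lies in $[L^{-2},L^2]$, and the lemma follows.
\end{proof}

\section{Ward identities for the SLE loop measure}\label{sec:ward}

\subsection{Variation of a hull}

A \emph{test function} on $\mc H$ is a finite sum of products $\chi(r,a)P$, where $\chi$ is smooth with compact support and $P$ is a polynomial in finitely many of the $b_k$ and $\bar b_k$.

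Let $E$ be a hull, and let $\mu\in L^\infty(\C)$ have bounded support and vanish on $E$. For small real $t$, let $\omega_t(z)=z+O(1/z)$ be the quasiconformal map with Beltrami coefficient $t\mu$. Its derivative at $t=0$ is the Cauchy transform
\[
\mc C\mu(z)=\frac1\pi\int\frac{\mu(x)}{z-x}\,\dd^2x .
\]
For a test function $F$ we put $D_\mu F(E)=\frac{\dd}{\dd t}\big|_{t=0}F(\omega_t(E))$.

Let $\tilde\mu=g_E^*\mu$, and let $\sigma_t$ be the quasiconformal self-map of $\D^*$ with Beltrami coefficient $t\tilde\mu$ that fixes $\infty$ and has $\sigma_t'(\infty)>0$. Then $g_{\omega_t(E)}=\omega_t\circ g_E\circ\sigma_t^{-1}$. Writing $\dot\sigma=\zeta p(\zeta)$, we get
\begin{equation}\label{eq:gdot}
\dot g_E=(\mc C\mu)\circ g_E-\zeta g_E'\,p .
\end{equation}
The function $p$ solves $\bar\partial p=\tilde\mu/\zeta$, is imaginary on the unit circle and is real at $\infty$. Thus
\[
p(\zeta)=\frac1{2\pi}\int_{\D^*}\bigg(\frac{\tilde\mu(x)}{x^2}\,\frac{\zeta+x}{\zeta-x}-\frac{\overline{\tilde\mu(x)}}{\bar x^2}\,\frac{1+\bar x\zeta}{1-\bar x\zeta}\bigg)\dd^2x .
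\]
Expanding \eqref{eq:gdot} at $\infty$ shows that $D_\mu F$ is real linear in $\mu$ and that
\begin{equation}\label{eq:Dbound}
|D_\mu F(E)|\le C(F,N)\big(\|\mu\|_{L^1}+\|g_E^*\mu\|_{L^1}\big)\quad\text{if }\supp\mu\subset\overline{D(0,N)} .
\end{equation}

Now let $v$ be a polynomial, regarded as a vector field. Let $\chi_0$ be a smooth compactly supported function equal to $1$ near $E$, and take $\mu=\bar\partial(\chi_0v)$, so that $\mc C\mu=\chi_0v$. Write
\[
\frac{v(g_E(\zeta))}{\zeta g_E'(\zeta)}=\sum_kh_k\zeta^k .
\]
By \eqref{eq:gdot}, this series equals $\dot g_E/(\zeta g_E')+p$ near the unit circle. The first term is holomorphic in $\D^*$ and real at $\infty$. The Laurent coefficients of the second satisfy $p_{-k}=-\bar p_k$. Comparing coefficients gives the formula of Duren and Schiffer \cite{DS},
\begin{equation}\label{eq:DS}
\dot g_E=\zeta g_E'\Big(\Re h_0+\sum_{k\ge1}(h_{-k}+\bar h_k)\zeta^{-k}\Big).
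\end{equation}
In this case we write $D_vF$ for $D_\mu F$. It is a test function and does not depend on $\chi_0$. It is also the derivative of $F$ along the flow of $v$, because the flow of $\chi_0v$ has Beltrami coefficient $t\mu+O(t^2)$.

Finally we define, using a large positively oriented circle and Stokes' theorem,
\begin{equation}\label{eq:sv}
s_v(E):=\frac1{2\pi i}\oint v\,\mc S(g_E^{-1})\,\dd z=-\frac1\pi\int\bar\partial(\chi_0v)\,\mc S(g_E^{-1})\,\dd^2z .
\end{equation}

\begin{df}
Fix $c\in\R$ and put
\[
\mc W_vF:=D_vF+\frac c6\,\Re(s_v)\,F .
\]
A probability measure $\nu$ on $\Sigma$ \emph{satisfies the Ward identities} with central charge $c$ if $\hat\nu(\mc W_vF)=0$ for all polynomials $v$ and all test functions $F$.
\end{df}

\subsection{Characterization of the SLE loop measure}

\begin{prop}[See \cite{GQW,BJ1}]\label{prop:sle_ward}
For $0<\kappa\le4$, the measure $\nu_\kappa$ satisfies the Ward identities with central charge $c=c(\kappa)$.
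\end{prop}

\begin{proof}
The cited papers work with loops surrounding the origin, so we recall the argument. Let $D$ be a disk containing the union of the hulls in $\supp F$ in a compact subset. Let $\varphi_t$ be the flow of $\chi_0v$, where $\chi_0=1$ near $\overline D$. For a loop $\eta\subset D$, let $\mc L_t(\eta)$ be the normalized Brownian loop measure of the loops that meet both $\varphi_t(\eta)$ and $\Chat\smallsetminus\varphi_t(D)$. For small $t$, conformal restriction covariance (see \cite{Zhan} and \cite[Lem.\,2.2]{GQW}) states that
\[
\int_{\eta\subset D}F(\varphi_t(\eta))\,e^{\frac c2(\mc L_0(\eta)-\mc L_t(\eta))}\,\dd\mu_\kappa=\int F\,\dd\mu_\kappa .
\]
By \cite[Prop.\,3.1]{GQW}, we have $\frac{\dd}{\dd t}\mc L_t(\eta)=-\frac13\Re s_v(\varphi_t(\eta))$ for every Jordan curve $\eta\subset D$. So the integrand on the left has bounded $t$-derivative. It is supported in a fixed compact subset of $\mc H$, which has finite measure by Proposition~\ref{prop:finite}. Differentiating at $t=0$ gives $\mu_\kappa(\mc W_vF)=0$.
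\end{proof}

\begin{thm}\label{thm:unique}
For each $c\le1$, at most one probability measure $\nu$ on $\Sigma$ satisfies the Ward identities with central charge $c$. It has
\begin{equation}\label{eq:b1}
\nu(|b_1|^2)=\frac{2}{26-c}.
\end{equation}
\end{thm}

\begin{proof}
Give $b_j$ the weight $j+1$. Let $\mc P=\C[b_1,b_2,\dots]$, and let $\mc P_n$ be its finite-dimensional subspace of weight $n$. Let $\nu$ be a solution.

\smallskip
\emph{Step 1: identities on $\Sigma$.} The derivation $\partial_v:=\frac12(D_v-iD_{iv})$ is complex linear in $v$, and the Ward identities give
\begin{equation}\label{eq:ward_complex}
\hat\nu\Big(\partial_vF+\frac c{12}s_vF\Big)=0 .
\end{equation}
By \eqref{eq:DS},
\begin{equation}\label{eq:del}
\partial_vg_E=\zeta g_E'\Big(\frac{h_0}2+\sum_{k\ge1}h_{-k}\zeta^{-k}\Big),\qquad
\overline{\partial_v\overline{g_E}}=\zeta g_E'\Big(\frac{\bar h_0}2+\sum_{k\ge1}\bar h_k\zeta^{-k}\Big).
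\end{equation}
In particular $\partial_vr=rh_0/2$, $\partial_va=rh_{-1}$ and $\partial_v\bar a=rh_1$.

For $n\ge-1$ consider the polynomial
\[
v_n(z)=r^{-n}(z-a)^{n+1}=\sum_j\alpha_j(r,a)z^j,
\]
which depends on the hull, and put $\partial_n=\sum_j\alpha_j\partial_{z^j}$. The series attached to $v_n$ is
\[
\frac{g^{n+1}}{\zeta g'}=\sum_{k\le n}h^{(n)}_k\zeta^k,\qquad h^{(n)}_k\in\mc P_{n-k},\quad h^{(n)}_n=1 .
\]
Moreover, $s_n:=s_{v_n}$ is the coefficient of $z^{-n-2}$ in $\mc S(g^{-1})$, so $s_n\in\mc P_n$. For $n\ge0$, the derivatives of $v_n$ in $r$ and $a$ are $-nv_n/r$ and $-(n+1)v_{n-1}/r$. Hence
\[
\sum_j\partial_{z^j}\alpha_j=-\frac nr\,\partial_nr-\frac{n+1}r\,\partial_{n-1}a=-\frac n2h^{(n)}_0-(n+1)h^{(n-1)}_{-1}.
\]
Apply \eqref{eq:ward_complex} to $v=z^j$ and $F=\alpha_j\chi P$, where $\int\chi\,r^{-3}\dd r\,\dd^2a=1$, and sum over $j$. Since $\int(\partial_n\chi)\,r^{-3}\dd r\,\dd^2a=h^{(n)}_0$, we obtain
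\begin{equation}\label{eq:ward_sigma}
\nu(\partial_nP+\theta_nP)=0
\end{equation}
for all $n\ge0$ and all polynomials $P$ in the $b_k,\bar b_k$, where
\[
\theta_n=\Big(1-\frac n2\Big)h^{(n)}_0-(n+1)h^{(n-1)}_{-1}+\frac c{12}s_n\in\mc P_n .
\]

\smallskip
\emph{Step 2: raising and lowering operators.} The first formula in \eqref{eq:del} shows that $\partial_n$ maps $\mc P_l$ to $\mc P_{l+n}$. The second shows that for $Q\in\mc P$,
\[
\partial_n\overline Q=\sum_{k=0}^nh_k^{(n)}\,\overline{\ell_kQ},
\]
where $\ell_0=-\frac12\sum_j(j+1)b_j\,\partial/\partial b_j$ and
\[
\ell_k=\frac{\partial}{\partial b_{k-1}}-\sum_{j\ge1}jb_j\frac{\partial}{\partial b_{j+k}}\qquad(k\ge1),
\]
the first term being absent for $k=1$. The operator $\ell_k$ lowers the weight by $k$. If $b_j$ is the last variable on which $Q$ depends, then $\ell_{j+1}Q=\partial Q/\partial b_j\ne0$. Therefore
\begin{equation}\label{eq:kernel}
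\ell_kQ=0\text{ for all }k\ge1\quad\Longrightarrow\quad Q\text{ is constant.}
\end{equation}

Define operators $A_n$ on $\mc P$ recursively by
\[
A_nP=\partial_nP+\theta_nP-\sum_{k=0}^{n-1}A_k\big(h_k^{(n)}P\big).
\]
The operator $A_n$ raises the weight by $n$, and it depends on $c$ but not on $\nu$. Put $\langle P,Q\rangle=\nu(P\overline Q)$. Applying \eqref{eq:ward_sigma} to $P\overline Q$ and using induction on $n$, we find
\begin{equation}\label{eq:adjoint}
\langle A_nP,Q\rangle=-\langle P,\ell_nQ\rangle,\qquad P,Q\in\mc P .
\end{equation}

\smallskip
\emph{Step 3: the moments are determined.} By \eqref{eq:adjoint}, the null space of the semidefinite form $\langle\cdot,\cdot\rangle$ is stable under all $\ell_n$. If it were nonzero, a nonzero element of least top weight would be constant by \eqref{eq:kernel}, contradicting $\langle1,1\rangle=1$. So the form is positive definite.

Let $l\ge1$, and let $Q\in\mc P_l$ be orthogonal to $A_n\mc P_{l-n}$ for $1\le n\le l$. By \eqref{eq:adjoint}, each $\ell_nQ$ with $n\ge1$ vanishes, so $Q=0$ by \eqref{eq:kernel}. Hence
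\[
\mc P_l=\sum_{n=1}^lA_n\mc P_{l-n}.
\]
This equality does not involve $\nu$. For any solution, \eqref{eq:adjoint} with $Q=1$ now shows that $\mc P_l$ is orthogonal to the constants for $l\ge1$. This determines $\langle1,Q\rangle$ for all $Q$. Then \eqref{eq:adjoint} determines $\langle P,Q\rangle$ by induction on the weight of $P$. The functions $P\overline Q$ span a dense subspace of $C(\Sigma)$ by the Stone--Weierstrass theorem, so the solution is unique.

Finally, direct expansion gives $h_0^{(2)}=4b_1$, $h_1^{(2)}=0$, $h^{(1)}_{-1}=3b_1$, $s_2=6b_1$, $\theta_0=0$ and $\partial_0b_1=b_1$. Thus
\[
A_21=\theta_2-4b_1=\Big(-9+\frac c2-4\Big)b_1=-\frac{26-c}2\,b_1 .
\]
Since $\ell_2b_1=1$, formula \eqref{eq:b1} is the case $n=2$, $P=1$, $Q=b_1$ of \eqref{eq:adjoint}.
\end{proof}

\section{Ward identities on the Bers slice}\label{sec:bulk}

In this section $c\in\R$ is fixed and $m$ is the measure \eqref{eq:leb_ensemble} on $B_Y$. Our goal is the following approximate Ward identity. It will be essential that $C$ does not depend on $R$.

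\begin{thm}\label{thm:bulk_ward}
For every polynomial $v$ and test function $F$ there is $C=C(v,F)$ with the following property. Given $R,\vare>0$, if $\sys Y$ is large enough, then every Lipschitz function $w\ge0$ on $B_Y$ supported in $B_Y(R)$ satisfies
\[
\bigg|\int\hat\nu_\psi(\mc W_vF)\,w\,\dd m\bigg|\le\frac C{|Y|}\int\|\dd w\|\,\dd m+\vare\int w\,\dd m .
\]
\end{thm}

\subsection{The space of developing maps}

Let $\mc F$ be the set of developing maps $f$ with $\infty\in\Omega^*$. Each determines a hull $E_f=\overline{f(\D)}$. We use the coordinates
\[
\psi=\mc S(f),\qquad j=(j_0,j_1,j_2)=(f(0),f'(0),f''(0)),
\]
which identify $\mc F$ with an open subset of $Q(Y)\times\C^3$. The values of $f$ and the elements of $\Gamma_f$ are holomorphic in these coordinates. The coefficients of $g_{E_f}$ are smooth, by the Ahlfors--Bers theorem. The group $\Gamma$ acts freely and properly on $\mc F$ by precomposition. We equip $\mc F$ with the measure
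\[
\dd f:=|j_1|^{-6}\,\dd^2j_0\,\dd^2j_1\,\dd^2j_2\,\dd\psi .
\]

Postcomposition with a local biholomorphism $\varphi$ acts on $2$-jets with complex Jacobian $\varphi'(j_0)^3$. It therefore preserves the form
\begin{equation}\label{eq:form}
j_1^{-3}\,\dd j_0\wedge\dd j_1\wedge\dd j_2 .
\end{equation}
The group $\pslt$ acts simply transitively on $2$-jets, so this form defines a Haar measure $\dd A$. The fiber $\mc F_\psi$ over $\psi$ consists of maps $A\circ f_0$, and the measure on it is $\dd A$. Since $\pslt$ is unimodular, this description depends neither on the choice of $f_0$ nor on the base point $0\in\D$. In particular $\dd f$ is $\Gamma$-invariant.

\begin{lemma}\label{lem:haar}
There is an identification $\mc F_\psi/\Gamma\simeq\R_+\times\C\times T^1X$ under which $E_f=(r,a,g_u)$, the point $\infty\in\Omega^*$ projects to the base point of $u$, and
\[
\dd A=r^{-3}\,\dd r\,\dd^2a\,\dd u .
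\]
Here $\dd u$ is the Liouville measure, of total mass $2\pi|Y|$. In particular, $f\mapsto E_f$ pushes $\dd A$ forward to $2\pi|Y|\,\hat\nu_\psi$.
\end{lemma}

\begin{proof}
Fix a developing map $f_0$ with Schwarzian $\psi$ and with $\Omega_0^*\subset\C$. For $f=A\circ f_0\in\mc F_\psi$, the map $G=A^{-1}\circ g_{E_f}$ uniformizes $\Omega_0^*$. Write
\[
G(1/y)=p_0+p_1y+p_2y^2+\cdots .
\]
The pair $(p_0,\arg p_1)$ is a unit tangent vector $u$ of $\Omega_0^*$. It determines $G$, and we have $|p_1|^2=4/\rho(p_0)$ and $g_{E_f}=a+rg_u$. Conversely, $(r,a,u)$ determines $A$. This gives the identification.

Haar measure is invariant under inversion, so $\dd A$ can be computed from the $2$-jet of $A^{-1}(1/x)$ at $x=0$. Since $1/g_{E_f}^{-1}(1/x)=rx+rax^2+O(x^3)$, this jet is $(p_0,\,rp_1,\,2rap_1+2r^2p_2)$. Substituting in \eqref{eq:form} gives
\[
\dd A=4|p_1|^{-2}\,\dd^2p_0\,\dd(\arg p_1)\,r^{-3}\,\dd r\,\dd^2a=r^{-3}\,\dd r\,\dd^2a\,\dd u .\qedhere
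\]
\end{proof}

\subsection{An equivariant vector field}

Fix $v$, $F$ and $R$. Choose $N$, depending only on $F$, so that every hull in $\supp F$ lies in $D(0,N/4)$ and has diameter at least $2/N$. Define $\Gamma$-invariant sets $\mc O_0\subset\mc O\subset\mc F$ by
\begin{align*}
\mc O_0&=\{f:\ \mc S(f)\in B_Y(R),\ E_f\in\supp F\},\\
\mc O&=\{f:\ d_T(0,\mc S(f))<R+1,\ E_f\subset D(0,N/2),\ \diam E_f>1/N\}.
\end{align*}
The set $\mc O$ is open, and $\mc O_0/\Gamma$ is compact by Lemma~\ref{lem:haar}. In the rest of this section, $o(1)$ denotes a quantity that tends to $0$ as $\sys Y\to\infty$, uniformly in $f$, with $v$, $F$ and $R$ fixed. Constants $C'$ may depend on $v$, $F$ and $R$, but not on $Y$ or $f$.

Let $\chi_0$ be a smooth function equal to $1$ on $D(0,N)$ and supported in $D(0,2N)$, and put $\mu_0=\bar\partial(\chi_0v)$. Then $\mu_0$ is supported in $\Delta=\Chat\smallsetminus D(0,N)$. For $f\in\mc O$, the Schwarz lemma shows that $\Delta$ lies within hyperbolic distance $\log3<2$ of $\infty$ in $\Omega^*$. When the systole is large, the sets $\gamma(\Delta)$, $\gamma\in\Gamma_f$, are therefore disjoint. Those with $\gamma\ne1$ are at distance at least $\sys X-2$ from $\infty$. Put
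\[
\mu_1=\sum_{\gamma\in\Gamma_f\smallsetminus\{1\}}\gamma_*\mu_0 .
\]
Then $\|\mu_1\|_\infty=\|\mu_0\|_\infty$, and parts (ii) and (iii) of Lemma~\ref{lem:quasi} give
\begin{equation}\label{eq:small}
\|\mu_1\|_{L^1}+\|g_{E_f}^*\mu_1\|_{L^1}=o(1).
\end{equation}

The Beltrami differential $\mu_0+\mu_1$ is $\Gamma_f$-invariant and vanishes on $E_f$. If $\omega_t$ is the associated family of quasiconformal maps, then $\omega_t\circ f$ is a path in $\mc F$. Its velocity at $t=0$ is
\begin{equation}\label{eq:xi}
\xi(f)=(v+\mc C\mu_1)\circ f .
\end{equation}
This defines a $\Gamma$-invariant vector field $\xi$ on $\mc O$. A change of variables gives
\[
\mc C\mu_1(f(\zeta))=\frac1\pi\sum_{\gamma\in\Gamma_f\smallsetminus\{1\}}\int\frac{\mu_0(x)\,\gamma'(x)^2}{f(\zeta)-\gamma(x)}\,\dd^2x .
\]
Each term is holomorphic in $(f,\zeta)$ and the partial sums are locally bounded. Hence $\xi$ is holomorphic.

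\begin{lemma}\label{lem:derivatives}
On $\mc O$, the derivatives along the real flow of $\xi$ satisfy
\[
\xi V_R=\pi\Re s_v(E_f),\qquad \xi\big(F(E_f)\big)=D_vF(E_f)+o(1).
\]
If $w$ is differentiable at $\psi$ and $\dd w$ is represented by the quadratic differential $q$, lifted to $\Omega^*$, then $|\xi w|\le\|\mu_0\|_\infty\int_\Delta|q|$.
\end{lemma}

\begin{proof}
The vector $\xi(f)$ projects to the tangent vector $\mu_0+\mu_1$ of $B_Y$. For any quadratic differential $q$ on $X$, unfolding gives $\int_Xq\,(\mu_0+\mu_1)=\int_\Delta q\,\mu_0$. This proves the last claim. Together with Theorem~\ref{thm:VR} and \eqref{eq:sv}, it also proves the first. Finally, $\xi(F(E_f))=D_vF+D_{\mu_1}F$, and the last term is $o(1)$ by \eqref{eq:Dbound} and \eqref{eq:small}.
\end{proof}

\subsection{The divergence}

\begin{prop}\label{prop:div}
On $\mc O_0$, the divergence of $\xi$ with respect to $\dd f$ is $o(1)$.
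\end{prop}

\begin{proof}
Fix $f\in\mc O_0$. We may precompose all developing maps with one automorphism of $\D$ and conjugate $\Gamma$ accordingly. This preserves $\xi$ and the Haar measure on the fibers, and it acts linearly on $\psi$, so it does not change the divergence. We may thus assume that $f(0)$ is the point $z_0$ of Lemma~\ref{lem:quasi}.

The measure $\dd f$ is the squared modulus of a holomorphic volume form. So the divergence is twice the real part of the complex divergence. The latter is the sum of a contribution from the coordinates $j$ and one from $\psi$.

\smallskip
\emph{Step 1: the jet coordinates.} The $j$-component of $\xi$ is the $2$-jet at $0$ of \eqref{eq:xi}. The term $v\circ f$ contributes zero, because the flow of $v$ preserves \eqref{eq:form}.

For the other term, Koebe's theorems give $|j_1|\ge1/C'$ and $|j|\le C'$. Hence there is a polydisk of radius $1/C'$ about $j$ on which the maps $A\circ f$ with the same Schwarzian remain in $\mc O$, and $A(z_0)$ remains at distance at least $1/C'$ from $A(\Lambda)$. On this polydisk the $2$-jet of the second term of \eqref{eq:xi} is holomorphic, and it is $o(1)$ by \eqref{eq:small}. By Cauchy's estimates its contribution to the divergence is $o(1)$.

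\smallskip
\emph{Step 2: the $\psi$-contribution as a trace.} The $\psi$-component of $\xi$ is
\[
\big((v+\mc C\mu_1)'''\circ f\big)\,f'^2 .
\]
The vector fields $\mc C(\gamma_*\mu_0)$ and $\gamma_*(\chi_0v)$ differ by a holomorphic vector field on $\Chat$, that is, by a quadratic polynomial. On $\Omega$ we have $\gamma_*(\chi_0v)=\gamma_*v$. Moreover, the third derivative is M\"obius equivariant as a map from vector fields to quadratic differentials. So the $\psi$-component of $\xi$ equals
\[
\Theta\big((v'''\circ f)\,f'^2\big),\qquad\text{where }\ \Theta\phi=\sum_{\gamma\in\Gamma}(\phi\circ\gamma)\,\gamma'^2 .
\]
The Poincar\'e series $\Theta$ is a bounded operator from integrable holomorphic functions on $\D$ to $Q(Y)$. The map $f\mapsto(v'''\circ f)f'^2$ is pointwise holomorphic and bounded in $L^1(\D)$ on $\mc O$, hence holomorphic as a map to $L^1(\D)$. We may therefore differentiate under $\Theta$.

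For a holomorphic function $\phi$ on $\D$, let $y_\phi$ be the holomorphic function on $\Omega$ defined by
\[
(y_\phi'''\circ f)\,f'^2=\phi,\qquad y_\phi(z_0)=y_\phi'(z_0)=y_\phi''(z_0)=0 ,
\]
and put
\[
T\phi:=\big((v''''y_\phi+2v'''y_\phi')\circ f\big)\,f'^2 .
\]
If $\psi$ varies in the direction $\phi\in Q(Y)$ with $j$ fixed, then $\dot f=y_\phi\circ f$, and the variation of $(v'''\circ f)f'^2$ is $T\phi$. So the $\psi$-contribution is the trace of $\Theta T$ on $Q(Y)$.

Let $(\phi_i)$ be an orthonormal basis of $Q(Y)$ for the norm $(\int_Y|\phi|^2\rho^{-1})^{1/2}$. Unfolding the Poincar\'e series, we get
\begin{equation}\label{eq:trace}
\tr(\Theta T)=\sum_i\int_\D(T\phi_i)\,\bar\phi_i\,\rho_\D^{-1}\,\dd^2\zeta=\int_\D(Tk_\zeta)(\zeta)\,\dd^2\zeta,
\end{equation}
where $k_\zeta=\rho_\D(\zeta)^{-1}\sum_i\overline{\phi_i(\zeta)}\,\phi_i$. By the reproducing formula on the disk,
\[
k_\zeta=\Theta k^0_\zeta,\qquad k_\zeta^0(x)=\frac3\pi\,\frac{(1-|\zeta|^2)^2}{(1-x\bar\zeta)^4}.
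\]

\smallskip
\emph{Step 3: passage to the disk.} If $x$ and $\zeta$ are at hyperbolic distance $t$, then
\[
\frac{|k^0_\zeta(x)|}{\rho_\D(x)}=\frac3{4\pi}\cosh^{-4}(t/2)\le4e^{-2t}.
\]
When $\sys Y\ge1$, a ball of radius $t$ contains $O(e^t)$ points of any $\Gamma$-orbit, with a universal constant. Consequently $\|k_\zeta\|_\infty$ is bounded by a universal constant. For the same reason, $k_\zeta(x)-k_\zeta^0(x)=o(1)$ uniformly for $(x,\zeta)$ in any compact subset of $\D^2$.

If $\|\phi\|_\infty\le1$, then $|y_\phi'''|\le\rho_\Omega\le4\delta^{-2}$. Integrating along the path of Lemma~\ref{lem:quasi}(i) gives $|y_\phi''(z(s))|\le C'/(s+\delta(z))$. Two more integrations give $|y_\phi|+|y_\phi'|\le C'(1+|\log\delta|)$. Thus
\[
|(Tk_\zeta)(\zeta)|\le C'\big(1+|\log\delta(f(\zeta))|\big)\,|f'(\zeta)|^2 .
\]
By parts (ii) and (iii) of Lemma~\ref{lem:quasi}, the contribution of $\{s<|\zeta|<1\}$ to \eqref{eq:trace} tends to $0$ as $s\to1$, uniformly in $Y$ and $f$.

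For fixed $s<1$, the distortion theorem bounds $\sup_{|\zeta|\le s}|T\phi|$ by a constant times $\sup_{|\zeta|\le s}|\phi|$, where the constant does not depend on $Y$ or $f$. So the remaining part of \eqref{eq:trace} is
\begin{equation}\label{eq:disk_trace}
\int_{|\zeta|\le s}(Tk^0_\zeta)(\zeta)\,\dd^2\zeta+o(1).
\end{equation}

\smallskip
\emph{Step 4: triangularity.} If $\phi(x)=x^n$, then $y_\phi$ vanishes to order $n+3$ at $z_0$, so $T\phi$ vanishes to order at least $n+2$ at $0$. Hence $\bar\zeta^{\,n}\,(T\phi)(\zeta)$ has mean zero on every circle centered at the origin. Now $k_\zeta^0(x)$ is $(1-|\zeta|^2)^2$ times a power series in $x\bar\zeta$, which converges uniformly for $|x|,|\zeta|\le s$. So the integral in \eqref{eq:disk_trace} is zero. Letting first $\sys Y\to\infty$ and then $s\to1$ shows that $\tr(\Theta T)=o(1)$.
\end{proof}

\subsection{Integration by parts}

\begin{proof}[Proof of Theorem~\ref{thm:bulk_ward}]
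The function $\Psi(f)=w(\psi)\,F(E_f)\,e^{cV_R(\psi)/6\pi}$ is locally Lipschitz on $\mc O/\Gamma$ and is supported in the compact set $\mc O_0/\Gamma$. Hence
\[
\int_{\mc O/\Gamma}(\xi\Psi+\Psi\Div\xi)\,\dd f=0 .
\]
By Lemma~\ref{lem:derivatives} and Proposition~\ref{prop:div}, this reads
\[
\int_{\mc O_0/\Gamma}\big(w\,\mc W_vF+F\,\xi w+o(1)\,w\big)\,e^{cV_R/6\pi}\,\dd f=0 .
\]
We integrate over the fibers using Lemma~\ref{lem:haar} and divide by $2\pi|Y|$. The first term becomes $\int\hat\nu_\psi(\mc W_vF)\,w\,\dd m$. The third is $o(1)\int w\,\dd m$, because $(r,a)$ ranges over a fixed compact set.

For the second term, recall that $\Delta$ projects injectively into the hyperbolic ball $B_u\subset X$ of radius $2$ about the base point of $u$. So $|\xi w|\le\|\mu_0\|_\infty\int_{B_u}|q|$. These balls are embedded and have area $2\pi(\cosh2-1)$. By Fubini's theorem,
\[
\frac1{2\pi|Y|}\int_{T^1X}\Big(\int_{B_u}|q|\Big)\dd u=\frac{2\pi(\cosh2-1)}{|Y|}\,\|\dd w\| .
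\]
So the second term is at most $C|Y|^{-1}\int\|\dd w\|\,\dd m$ in absolute value. Here $C$ depends only on $\|\mu_0\|_\infty$, $\sup|F|$ and $\supp F$, and hence only on $v$ and $F$.
\end{proof}

\section{Comparison with the Weil--Petersson volume}\label{sec:wp}

For a Fuchsian or quasi-Fuchsian surface group $\Gamma'$, let
\[
Z(\Gamma')=\prod_{\{\gamma\}}\prod_{k\ge2}(1-\lambda_\gamma^k),
\]
where $\{\gamma\}$ runs over the primitive conjugacy classes and $\lambda_\gamma$ is the multiplier, with $|\lambda_\gamma|<1$. The \emph{Bers operator} sends the conjugate of a holomorphic quadratic differential $q$ on $X$ to the differential
\[
(\mathbf K\bar q)(z)=\frac{12}\pi\int_{\Omega^*}\frac{\overline{q(x)}\,\rho(x)^{-1}}{(z-x)^4}\,\dd^2x
\]
on $\Omega/\Gamma_f=Y$.

\begin{thm}[McIntyre--Teo \cite{MT}]\label{thm:MT}
Let $\Gamma_X$ be the Fuchsian group of $X$, and take adjoints for the Petersson inner products. Up to a factor depending only on the genus,
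\[
\det(\mathbf K\mathbf K^*)=\frac{Z(\Gamma_X)\,Z(\Gamma)}{|Z(\Gamma_f)|^2}\,\exp\Big(-\frac{26}{6\pi}V_R\Big).
\]
\end{thm}

This is the case $n=2$ of the main theorem of \cite{MT}, combined with the D'Hoker--Phong formula recalled there. In \cite{MT} the determinant is written $\det N_+\det N_-$, and the exponential is $\exp(\frac{13}{12\pi}S)$, where $S$ is the classical Liouville action. By \cite{TT03}, $S+4V_R$ depends only on the genus.

\begin{prop}\label{prop:wp}
Given $R,\vare>0$, if $\sys Y$ is large enough, then there is a constant $C_Y$ such that on $B_Y(R)$,
\[
\bigg|\log\frac{\dd\psi}{\dd\!\vol_{\WP}}+\frac{26}{6\pi}V_R-C_Y\bigg|\le\vare|Y| .
\]
\end{prop}

\begin{proof}
The derivative of the Bers embedding sends the harmonic Beltrami differential $\bar q/\rho$ to $-\frac12\mathbf K\bar q$. So $\dd\psi/\dd\!\vol_{\WP}$ is a constant multiple of $\det(\mathbf K\mathbf K^*)$. For large systole, all multipliers of $\Gamma_f$ and $\Gamma_X$ have modulus at most $1/2$. By Theorem~\ref{thm:MT}, it is then enough to prove that both groups satisfy
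\begin{equation}\label{eq:multipliers}
\sum_{\{\gamma\}}|\lambda_\gamma|^2=o(|Y|)\qquad\text{as }\sys Y\to\infty,
\end{equation}
uniformly on $B_Y(R)$. We treat $\Gamma_f$. The proof for $\Gamma_X$ is the same, with a round disk in place of $\Omega^*$.

For $\gamma\ne1$ and $z\in\Omega^*$, put
\[
\Xi_\gamma(z)=\frac1{|\gamma(z)-z|^4\,\rho(z)\,\rho(\gamma(z))} .
\]
This expression is invariant under M\"obius changes of coordinate, so $\Xi=\sum_{\gamma\ne1}\Xi_\gamma$ is a function on $X$. To estimate it at a point, normalize as in Definition~\ref{df:view}, so that the point is $\infty$. Then $|z|^4\rho(z)\to4$ as $z\to\infty$, and $\Xi_\gamma(\infty)=1/(4\rho(\gamma(\infty)))$. This is at most a universal constant times the Euclidean area of the hyperbolic unit ball about $\gamma(\infty)$. These balls are disjoint and lie at distance at least $\sys X-1$ from $\infty$. By Lemma~\ref{lem:quasi}, $\Xi\to0$ uniformly. Grouping the terms into conjugacy classes, we obtain
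\begin{equation}\label{eq:unfold}
\sum_{\{\gamma\}}\int_{\Omega^*/\langle\gamma\rangle}\Xi_\gamma\,\rho\,\dd^2z\le\int_X\Xi\,\rho\,\dd^2z=o(|Y|).
\end{equation}

To bound one term from below, normalize so that $\gamma(z)=\lambda_\gamma z$. Then
\[
\Xi_\gamma\,\rho=\frac{|\lambda_\gamma|^2}{|1-\lambda_\gamma|^4\,|z|^4\rho(z)} .
\]
The limit set is an $e^{2R}$-quasicircle through $0$ and $\infty$. So there is a point $z_1\in\Omega^*$ whose distance $\delta_1$ to $\Lambda$ is at least $|z_1|/C(R)$. The disk $D(z_1,\delta_1/2)$ has hyperbolic diameter at most $2\log3$, so it embeds in the quotient. On this disk $\rho\le16/\delta_1^2$ and $|z|\le(C(R)+1)\delta_1$. Hence the term of $\gamma$ in \eqref{eq:unfold} is at least $|\lambda_\gamma|^2$ times a positive constant depending only on $R$. This proves \eqref{eq:multipliers}.
\end{proof}

\section{Convergence to the SLE loop measure}\label{sec:conc}

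From now on $c=c(\kappa)$. Note that $|Y|\to\infty$ as $\sys Y\to\infty$.

\subsection{An isoperimetric inequality}

\begin{thm}\label{thm:expansion}
Let $0<\kappa\le4$ and let $\mc U$ be a weak neighborhood of $\nu_\kappa$. There is $\tau_0>0$ such that for every $R$, if $\sys Y$ is large enough in terms of $\kappa$, $\mc U$ and $R$, then
\[
m\{\psi\in B_Y(R):\nu_\psi\notin\mc U\}\le e^{-\tau_0|Y|}\,m\big(B_Y(R+1)\big).
\]
\end{thm}

\begin{proof}
The complement of $\mc U$ is covered by finitely many sets of the form $\{\nu:\nu(\Phi)\ge\nu_\kappa(\Phi)+2\}$, with $\Phi\in C(\Sigma)$ real. It suffices to bound the measure of
\[
\mc B=\{\psi\in B_Y(R):\nu_\psi(\Phi)\ge\nu_\kappa(\Phi)+2\}
\]
for one such $\Phi$. Let $\mc B_t$ be the closed $t$-neighborhood of $\mc B$ for $d_T$. By Lemma~\ref{lem:cont} there is $s\in(0,1]$, depending only on $\Phi$, such that for $\psi\in\mc B_s$ the measure $\nu_\psi$ lies in
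\[
\mc K=\{\nu:\nu(\Phi)\ge\nu_\kappa(\Phi)+1\}.
\]

The set $\mc K$ is a compact convex set of probability measures. By Proposition~\ref{prop:sle_ward} and Theorem~\ref{thm:unique}, each of its elements violates some Ward identity. The maps $\nu\mapsto\hat\nu(\mc W_vF)$ are continuous and affine. So there are finitely many pairs $(v_i,F_i)$ such that, after rescaling the $F_i$,
\[
\max_i|\hat\nu(\mc W_{v_i}F_i)|\ge2\qquad\text{for all }\nu\in\mc K .
\]

Let $w\ge0$ be a nonzero Lipschitz function supported in $\mc B_s\subset B_Y(R+1)$. The average of $\nu_\psi$ with respect to $w\,\dd m$ lies in $\mc K$, by convexity. Apply Theorem~\ref{thm:bulk_ward} to each pair $(v_i,F_i)$, with radius $R+1$ and $\vare=1$. For large systole we obtain
\begin{equation}\label{eq:cheeger}
\int w\,\dd m\le\frac C{|Y|}\int\|\dd w\|\,\dd m,
\end{equation}
where $C$ depends only on $\kappa$ and $\Phi$.

Put $h=eC/|Y|$. For $0\le t\le s-h$, take $w=\max\{0,1-d_T(\cdot,\mc B_t)/h\}$. This function equals $1$ on $\mc B_t$, is supported in $\mc B_{t+h}$, and has $\|\dd w\|\le1/h$ almost everywhere. So \eqref{eq:cheeger} gives $m(\mc B_t)\le e^{-1}m(\mc B_{t+h})$. Iterating,
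\[
m(\mc B)\le\exp\Big(1-\frac{s\,|Y|}{eC}\Big)\,m\big(B_Y(R+1)\big).
\]
Neither $s$ nor $C$ depends on $R$ or $Y$, and the theorem follows.
\end{proof}

\subsection{Proof of the main theorems}

The hypothesis $\kappa\le8/3$ is used only in the next lemma.

\begin{lemma}\label{lem:growth}
If $c\le0$, then $m(B_Y)\le e^{(1+|c|)|Y|}\,m(B_Y(1))$ for every $Y$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:VR}, the density of $m$ is at most $1$ on $B_Y$ and at least $e^{-|c||Y|/4\pi}$ on $B_Y(1)$. By \eqref{eq:nehari}, the ratio of the Lebesgue measures of $B_Y$ and $B_Y(1)$ is at most $(3\coth1)^{3|Y|/2\pi}\le e^{|Y|}$.
\end{proof}

Let $\PP^{\WP}_{Y,R}$ and $\PP^{\Leb}_{Y,R}$ be the probability measures on $B_Y(R)$ proportional to \eqref{eq:wp_ensemble} and \eqref{eq:leb_ensemble} respectively. Part (2) of the following theorem contains Theorems~\ref{thm:intro_wp} and \ref{thm:intro_leb}.

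\begin{thm}\label{thm:main}
Let $0<\kappa\le8/3$, and let $\PP_{Y,R}$ denote either $\PP^{\WP}_{Y,R}$ or $\PP^{\Leb}_{Y,R}$.
\begin{enumerate}
\item For every neighborhood $\mc U$ of $\nu_\kappa$ there are $\tau>0$ and $J<\infty$ with the following property. For every $T$, if $\sys Y$ is large enough, then
\begin{equation}\label{eq:main}
\PP_{Y,R}(\nu_\psi\notin\mc U)\le e^{-\tau|Y|}
\end{equation}
for all but at most $J$ of the integers $R\in[1,T]$.
\item If $\sys Y_n\to\infty$, there are integers $R_n\to\infty$ such that, for every $\mc U$, inequality \eqref{eq:main} holds with $(Y,R)=(Y_n,R_n)$ for all large $n$.
\end{enumerate}
\end{thm}

\begin{proof}
For integers $R\ge1$ put
\[
\beta_Y(R)=\frac1{|Y|}\log\frac{m(B_Y(R+1))}{m(B_Y(R))}\ge0 .
\]
Lemma~\ref{lem:growth} gives $\sum_R\beta_Y(R)\le1+|c|$. If the conclusion of Proposition~\ref{prop:wp} holds for $R$ and $\vare$, then the density of $\PP^{\WP}_{Y,R}$ with respect to $\PP^{\Leb}_{Y,R}$ is at most $e^{2\vare|Y|}$. If the conclusion of Theorem~\ref{thm:expansion} also holds, then in both ensembles
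\begin{equation}\label{eq:combined}
\PP_{Y,R}(\nu_\psi\notin\mc U)\le\exp\big(-(\tau_0-\beta_Y(R)-2\vare)\,|Y|\big).
\end{equation}

For (1), take $\tau=\tau_0/4$ and $\vare=\tau_0/8$. Then \eqref{eq:main} holds unless $\beta_Y(R)>\tau_0/2$. This happens for at most $J=2(1+|c|)/\tau_0$ values of $R$.

For (2), let $(\mc U_k)$ be a countable neighborhood basis at $\nu_\kappa$. Choose integers $T_n\to\infty$ so slowly that, for large $n$, Theorem~\ref{thm:expansion} applies to $Y_n$ for all $\mc U_k$ with $k\le T_n$ and all integers $R\le2T_n$, and Proposition~\ref{prop:wp} applies with $R=2T_n$ and $\vare=1/T_n$. Then choose an integer $R_n\in(T_n,2T_n]$ with $\beta_{Y_n}(R_n)\le(1+|c|)/T_n$. Given $\mc U$, we take $\tau_0$ to be the constant of some $\mc U_k\subset\mc U$, and \eqref{eq:combined} gives the claim.
\end{proof}

\begin{cor}\label{cor:H}
In the setting of Theorem~\ref{thm:main}\textnormal{(2)}, the total mean curvature of the Epstein--Poincar\'e surface facing $X$, divided by $|Y_n|$, converges in probability to $9/(2(26-c))$.
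\end{cor}

\begin{proof}
By \cite[Sec.\,3.2]{BBVW}, the form $H\,\dd a$ equals $(|\mc S(G^{-1})|/\rho)^2$ times the hyperbolic area form of $X$. For $g\in\Sigma$ we have $\mc S(g)=-6b_1\zeta^{-4}+\cdots$, so $|\mc S(g)|/\rho_{\D^*}=\frac32|b_1|$ at $\infty$. The quantity in question is therefore $\frac94\nu_\psi(|b_1|^2)$. Now apply Theorem~\ref{thm:main} and \eqref{eq:b1}.
\end{proof}

\section{Local finiteness of the SLE loop measure}\label{sec:finite}

We used above that $\mu_\kappa$ is a Radon measure on $\mc H$. The usual local finiteness statement concerns loops that wind around a given annulus, so we give a proof. By scaling, it is enough to show the following.

\begin{prop}\label{prop:finite}
For $0<\kappa\le4$ and $N<\infty$, the set $\mc E$ of loops in $D(0,N)$ with diameter greater than $1$ has finite $\mu_\kappa$-measure.
\end{prop}

\begin{proof}
Let $d=1+\kappa/8$, and let $\mc M$ be the $d$-dimensional Minkowski content measure of a loop $\eta$. It is finite and charges every subarc. Let $P_{x,y}$ be the law of the two-sided whole-plane SLE$_\kappa$ through $x$ and $y$. By \cite[Thm.\,4.2]{Zhan}, up to a constant factor,
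\begin{equation}\label{eq:twopoint}
\mu_\kappa(\dd\eta)\,\mc M(\dd x)\,\mc M(\dd y)=|x-y|^{2d-4}\,P_{x,y}(\dd\eta)\,\dd^2x\,\dd^2y .
\end{equation}
The family $P_{x,y}$ is M\"obius covariant and symmetric in $x,y$.

Under $P_{\infty,0}$, parametrize $\eta$ by $\mc M$ with $\eta(0)=0$. By \cite[Prop.\,1.1 and Sec.\,3.2]{Zhan2}, the curve is then self-similar of index $1/d$, and $\diam\eta([0,1])$ has finite moments of all positive orders. If $\mc M(\D)<t$, then $\eta([0,t])$ leaves $\D$. This event has probability at most $P_{\infty,0}(\diam\eta([0,1])\ge t^{-1/d})$. So $\mc M(\D)^{-4}$ is integrable. By scaling and the conformal covariance of $\mc M$,
\begin{equation}\label{eq:negative}
\int\mc M(D(x,\vare))^{-4}\,\dd P_{x,y}\le C\vare^{-8}\qquad\text{for }|x-y|\ge\tfrac12,\ \vare\le\tfrac18,
\end{equation}
and the same bound holds at $y$.

For $k\ge0$, let $I_k(\eta)$ be the $\mc M\otimes\mc M$-measure of the pairs $(x,y)$ with $|x-y|\ge1-2^{-k-1}$. If $|x-y|\ge1-2^{-k-2}$ and $\vare=2^{-k-3}$, then
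\[
I_k\ge\mc M(D(x,\vare))\,\mc M(D(y,\vare)).
\]
Hence \eqref{eq:twopoint}, \eqref{eq:negative} and the Cauchy--Schwarz inequality give
\[
\int_{\mc E}I_0\,\dd\mu_\kappa\le C_N,\qquad\int_{\mc E}\frac{I_{k+1}}{I_k^2}\,\dd\mu_\kappa\le C_N\,256^k .
\]
Suppose that $I_0\le512^{-1}$ and that $I_{k+1}\le512^kI_k^2$ for all $k$. Then $I_k\le512^{-k-1}$ by induction. This is impossible on $\mc E$, where $I_k\ge\mc M\otimes\mc M\{|x-y|\ge1\}>0$. So almost every loop in $\mc E$ violates one of these inequalities, and Markov's inequality gives
\[
\mu_\kappa(\mc E)\le512\,C_N+\sum_{k\ge0}512^{-k}\,C_N\,256^k<\infty .\qedhere
\]
\end{proof}

\end{document}
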